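\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Zhat}{\widehat{\ZZ}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ord}{ord}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{question}{Question}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}

\title{Torsion of elliptic curves and points of low degree on modular curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be an elliptic curve over a number field of degree $d$, with a rational point of order $N\ge 10$. We prove that $E$ has at least $\varphi(N)/2-56\,d\log N$ places of split multiplicative reduction whose Tamagawa number is divisible by $N$. We prove the analogous statement for every torsion subgroup. It follows that, up to logarithms, $N\ll d+\sqrt{d\,h(j(E))}$, whereas David's bound is linear in the height. We obtain the conjectured bound $d\log\log d$ for the torsion of all curves in a wide range of heights.
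\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field of degree $d$ and let $E$ be an elliptic curve over $K$. The Galois action on the torsion points of $E$ gives a representation
\[
\rho_E\colon \Gal(\overline K/K)\to \GL_2(\Zhat).
\]
Mazur's Program B \cite{Maz} asks, for each open subgroup $G$ of $\GL_2(\Zhat)$, which curves $E/K$ have image inside a conjugate of $G$. In essence, it asks for the $K$-points of the modular curves $X_G$.

Rakvi \cite{Rak} classified the curves $X_G$ that are isomorphic to $\mathbb P^1_\Q$. At the other end of the program, one wants to show that modular curves of large level have no unexpected points of low degree. For $X_1(N)$ there is a precise expectation.

\begin{question}[Hindry--Silverman \cite{HS99}]
Is $\#E(K)_{\rm tors}\ll d\log\log d$ for all $E$ and all $K$ of degree $d\ge3$?
\end{question}

In this article we show that a curve with much more torsion than this must degenerate at a very large number of places.

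Let $T\subseteq E(K)$ be a finite subgroup. Let $t$ be its order, $N$ its exponent, and $t^*$ the number of its elements of order $N$. Then $t^*\ge t\varphi(N)/N$, with equality if $T$ is cyclic. Let $r$ be the number of archimedean places of $K$. Let $s$ be the number of finite places at which $E$ has split multiplicative reduction and the image of $T$ in the component group has order $N$. Let $h$ be the absolute logarithmic Weil height of $j=j(E)$.

\begin{theorem}\label{first}
If $N\ge10$, then
\begin{equation}\label{eq:one}
t^*\le 2s+112\,d\log N .
\end{equation}
If moreover $h>0$, then
\begin{equation}\label{eq:two}
t^*\le 2s+20\,r+372\,\frac{t\log N}{h}.
\end{equation}
\end{theorem}

\begin{example}
Suppose that $E(K)$ has a point of prime order $p\ge 500\,d\log p$. Then $s\ge p/3$. So the product of the Tamagawa numbers of $E$ is divisible by $p^{\lceil p/3\rceil}$, and $dh\ge p^2/5$. David's bound \cite{Dav} gives only $dh\gg p$ when $p/(d\log p)$ is large.
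\end{example}

Let $D$ be the logarithm of the norm of the denominator ideal of $j$, so that $D\le dh$. Let $S$ be the number of all places of split multiplicative reduction of $E$. Put $L(x)=\log\log(x+16)$.

\begin{theorem}\label{second}
Let $t$ and $N$ be the order and the exponent of $E(K)_{\rm tors}$. Then
\begin{align*}
N&\ll d\log(2d)L(d)+\bigl(D\,L(D)\bigr)^{1/2},\\
t&\ll d\log(2d)L(d)+\min\Bigl\{\bigl(D\,L(D)\bigr)^{2/3},\ S\,L(S)\Bigr\}.
\end{align*}
There is an absolute constant $C$ such that the factor $\log(2d)$ can be deleted from both bounds whenever $h\ge C\log(2d)L(d)$. All constants are effective.
\end{theorem}

In particular, suppose that $h\ge C\log(2d)L(d)$. Then the bound asked for by Hindry and Silverman holds if $h\le\sqrt d$, and it holds at any height if $S\le d$. For the exponent of the torsion subgroup it holds if $h\le d$.

\begin{remark}
These results fall short of answering the question. We prove no bound that is independent of $E$: Theorem \ref{second} gives nothing close to linear when both $D$ and $S$ are very large compared with $d$. For curves of very small height it also loses a factor $\log d$.
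\end{remark}

\subsection{Related Work}
Merel \cite{Mer} bounded the torsion in terms of $d$ alone, and Yap \cite{Yap} has recently given another proof for torsion of prime order. The explicit bounds of Oesterl\'e and Parent \cite{Par} are exponential in $d$. Turcas \cite{Tur} deduces Serre's uniformity from the Bombieri--Lang conjecture. He also reports an announcement by Alp\"oge, without proofs, that includes a bound of order $d^4$ for the exceptional primes of non-CM curves. Neither statement implies the results above.

Hindry and Silverman \cite{HS99} proved $t\ll d\log(2d)$ when $j$ is integral. Clark and Pollack \cite{CP} proved $t\ll d\,L(d)$ for CM curves, which is optimal. For a general curve, work of Masser \cite{Mas} and David \cite{Dav} gives $t\ll d(h+\log 2d)$. For bounds in terms of the Szpiro ratio, see \cite{HS88} and \cite{Pet}.

Our proof uses two known ideas. The use of the positive Fourier coefficients of N\'eron functions is due to Hindry and Silverman \cite{HS88,HS99}. Smoothing the archimedean N\'eron function with the heat kernel is due to Elkies; see \cite{BPe}. These ideas are normally used to bound one average from below. Here we estimate every Fourier coefficient from both sides and then solve for the contributions of the individual places. The argument is close in spirit to Runge's method on modular curves \cite{BPa}; see \S\ref{sec:curves}.

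\subsection{Overview}
In \S\ref{sec:outline} we outline the proof. In \S\ref{sec:finite} and \S\ref{sec:infinite} we study N\'eron functions at the finite and the infinite places. In \S\ref{sec:measure} we combine them into a measure on the dual of $T$. We prove Theorem \ref{first} in \S\ref{sec:first} and Theorem \ref{second} in \S\ref{sec:second}. In \S\ref{sec:curves} we apply the results to general Galois images.

\subsection{Notations}
For a place $v$ of $K$, the absolute value $|\cdot|_v$ extends the usual one on $\Q_v$, and $d_v=[K_v:\Q_v]$. Thus $dh=\sum_v d_v\log^+|j|_v$. We write $e(x)=e^{2\pi ix}$, and $T^\vee$ for the character group of $T$. We write $\mu$ for the M\"obius function. The function $B_2$ has period $1$ and equals $x^2-x+1/6$ on $[0,1]$. All implied constants are absolute.

\section{Overview of the proof of Theorem \ref{first}}\label{sec:outline}

Let $\lambda_v$ be the N\'eron local height function of $E$ at $v$, normalized as in \cite[Theorem VI.1.1]{Sil}. It does not depend on the Weierstrass equation, and it is unchanged by finite extensions of $K_v$. Torsion points have canonical height $0$, so \cite[Theorem VI.2.1]{Sil} gives
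\begin{equation}\label{eq:global}
\sum_v d_v\lambda_v(Q)=0\qquad\text{for all } Q\in T\setminus\{0\}.
\end{equation}

At each place we approximate $\lambda_v$ by a function
\begin{equation}\label{eq:Pv}
P_v(Q)=\sum_{\psi\in T^\vee}m_v(\psi)\,\psi(Q),\qquad m_v(\psi)\ge0,
\end{equation}
defined on all of $T$. We write $W_v=P_v(0)$ for the total mass of $m_v$. Equation \eqref{eq:global} forces the measure $m=\sum_v d_vm_v$ to be almost uniform on $T^\vee$.

On the other hand, a place of multiplicative reduction contributes only to the powers of one character $\psi_v$. M\"obius inversion then shows that almost every character of order $N$ equals $\psi_v^{\pm1}$ for some such place $v$.

In \S\S\ref{sec:finite}--\ref{sec:first} we assume that $N\ge10$.

\section{N\'eron functions at finite places}\label{sec:finite}

Let $v$ be a finite place. If $|j|_v\le1$, put $P_v=0$ and $m_v=0$.

Suppose that $|j|_v>1$. Fix a Tate uniformization $E(\overline K_v)\simeq \overline K_v^\times/q^\ZZ$, where $|q|_v=|j|_v^{-1}$. If $Q$ corresponds to $u$, put
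\[
x_v(Q)=\frac{\log|u|_v}{\log|q|_v}\in\RR/\ZZ,\qquad \psi_v(Q)=e(x_v(Q)),\qquad a_v=\frac{\log|j|_v}{4\pi^2}.
\]
Then $\psi_v$ is a character of $T$. Define
\[
P_v(Q)=\tfrac12B_2(x_v(Q))\log|j|_v=a_v\sum_{k\ne0}\frac{\psi_v(Q)^k}{k^2}.
\]
This has the form \eqref{eq:Pv}, with
\begin{equation}\label{eq:mfinite}
m_v(\psi)=a_v\sum_{\substack{k\ne0\\ \psi_v^k=\psi}}\frac1{k^2},\qquad W_v=\frac{\log|j|_v}{12}.
\end{equation}

\begin{lemma}\label{finiteerror}
For every finite place $v$,
\[
\sum_{Q\in T\setminus\{0\}}|\lambda_v(Q)-P_v(Q)|\le-\log|N|_v .
\]
\end{lemma}

\begin{proof}
We may extend $K_v$. The formula for $P_v$ makes sense on all of $E[N]$, and $T\subseteq E[N]$. So it suffices to show that $\lambda_v-P_v$ is nonnegative on $E[N]\setminus\{0\}$ and has sum $-\log|N|_v$ there.

Suppose that $|j|_v\le1$. Choose a Weierstrass equation with good reduction. By \cite[Theorem VI.4.1]{Sil}, we have $\lambda_v(Q)=\frac12\log^+|x(Q)|_v$. The square of the $N$-th division polynomial is
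\[
N^2\prod_{Q\in E[N]\setminus\{0\}}(X-x(Q)).
\]
It has integral coefficients. Its reduction is nonzero, because multiplication by $N$ is a nonzero map on the special fibre. Hence its Gauss norm is $1$, which says that $\sum_Q\log^+|x(Q)|_v=-2\log|N|_v$.

Suppose that $|j|_v>1$, and represent $Q$ by $u$ with $|q|_v<|u|_v\le1$. By \cite[Theorem VI.4.2]{Sil}, the difference $\lambda_v(Q)-P_v(Q)$ is $0$ if $|u|_v<1$, and it is $-\log|1-u|_v\ge0$ if $|u|_v=1$. The points of $E[N]$ with $|u|_v=1$ are the $N$-th roots of unity $\zeta$. The claim follows from $\prod_{\zeta\ne1}(1-\zeta)=N$.
\end{proof}

\begin{lemma}\label{split}
Exactly $s$ finite places $v$ satisfy $|j|_v>1$ and have $\psi_v$ of order $N$. Moreover, $sN\log2\le D$.
\end{lemma}

\begin{proof}
Let $|j|_v>1$. If $E$ does not have split multiplicative reduction at $v$, then it is a nontrivial quadratic twist of the Tate curve \cite[\S V.5]{Sil}. Its $K_v$-points then correspond to elements $u$ of a quadratic extension whose norm lies in $q^\ZZ$. So $\psi_v^2=1$, and $\psi_v$ does not have order $N$.

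If the reduction is split multiplicative, then $x_v$ identifies the component group with $n^{-1}\ZZ/\ZZ$, where $n=-\ord_v(j)$. So the order of $\psi_v$ is the order of the image of $T$ in the component group. If this order is $N$, then $N$ divides $n$, and $v$ contributes at least $N\log 2$ to $D$.
\end{proof}

\section{N\'eron functions at infinite places}\label{sec:infinite}

Let $v$ be an archimedean place. Write $E(\CC)=\CC/\Lambda$ with $\Lambda=\ZZ+\tau\ZZ$ and $\tau$ in the standard fundamental domain. Put $y=\operatorname{Im}\tau$. Then $y\ge\sqrt3/2$, and $|\omega|\ge1$ for all nonzero $\omega\in\Lambda$.

The characters of $\CC/\Lambda$ are $e_\omega(z)=e(\operatorname{Im}(\bar\omega z)/y)$ for $\omega\in\Lambda$. The function $\lambda_v$ is the Green's function of $\CC/\Lambda$ with mean $0$ and singularity $-\log|z|$. Its Fourier series is
\[
\sum_{\omega\ne0}\frac{y}{2\pi|\omega|^2}\,e_\omega ;
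\]
see \cite{BPe}. By Poisson summation, the heat kernel has the two expressions
\begin{equation}\label{eq:heat}
H_u(z)=\sum_{\omega\in\Lambda}e^{-2\pi u|\omega|^2/y}e_\omega(z)
=\frac1{2u}\sum_{\omega\in\Lambda}e^{-\pi|z+\omega|^2/(2uy)}\qquad(u>0).
\end{equation}
For $z\ne0$ we have $\lambda_v(z)=\int_0^\infty(H_u(z)-1)\,du$. Indeed, both sides are integrable, are continuous away from $0$, and have the same Fourier coefficients.

We cut the integral at $u_0=1/(N^2y)$ and define
\begin{equation}\label{eq:Parch}
P_v(z)=\int_{u_0}^\infty(H_u(z)-1)\,du
=\sum_{\omega\ne0}\frac{y}{2\pi|\omega|^2}\,e^{-2\pi|\omega|^2/(Ny)^2}\,e_\omega(z).
\end{equation}
Letting $u_0$ depend on $y$ makes the error below independent of the height of $E$. Restricting the characters $e_\omega$ to $T$ puts $P_v$ in the form \eqref{eq:Pv}. Let $\psi_v$ be the restriction of $e_1$ to $T$, and let $a_v$ be the coefficient of $e_1$ in \eqref{eq:Parch}. Then $m_v(\psi_v)\ge a_v$.

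\begin{lemma}\label{archerror}
We have
\[
\sum_{Q\in T\setminus\{0\}}|\lambda_v(Q)-P_v(Q)|\le 2 .
\]
\end{lemma}

\begin{proof}
We have $\lambda_v-P_v=R-u_0$, where $R=\int_0^{u_0}H_u\,du\ge0$. Use the second expression in \eqref{eq:heat} and substitute $b=u_0/u$. This gives
\[
\sum_{Q\in E[N]\setminus\{0\}}R(Q)
=\frac12\int_1^\infty\sum_{\omega\in\Lambda\setminus N\Lambda}e^{-\pi b|\omega|^2/2}\,\frac{db}{b}
\le\frac1\pi\sum_{\omega\ne0}e^{-\pi|\omega|^2/2}.
\]
By Poisson summation, the sum $\sum_k e^{-\pi(k+x)^2/2}$ is largest at $x=0$. Hence
\[
\sum_{\omega\in\Lambda}e^{-\pi|\omega|^2/2}\le
\Bigl(\sum_{k\in\ZZ}e^{-\pi k^2/2}\Bigr)\Bigl(\sum_{l\in\ZZ}e^{-3\pi l^2/8}\Bigr)<1.42\cdot1.64<2.4 .
\]
So the values $R(Q)$ have sum less than $1/2$. Finally $t\le N^2$, so $tu_0\le 1/y<1.2$.
\end{proof}

\begin{lemma}\label{archmass}
The following inequalities hold.
\begin{enumerate}
\item[(i)] $a_v\ge1/8$.
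\item[(ii)] $\log^+|j|_v\le31\,W_v$.
\item[(iii)] $W_v\le4a_v+2\log N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $(Ny)^2\ge75$, we have $a_v\ge \frac{y}{2\pi}e^{-2\pi/75}\ge0.146\,y$. This gives (i).

By \cite[Lemma 1]{BMZ}, we have $|j|_v\le e^{2\pi y}+2079$. As $y\ge\sqrt3/2$, it follows that $\log^+|j|_v\le2\pi y+2.31\le9y$. The terms $\omega=\pm1$ in \eqref{eq:Parch} give $W_v\ge2a_v\ge0.292\,y$. This proves (ii).

For (iii), write $\omega=k+l\tau$ in \eqref{eq:Parch}. The terms with $l=0$ contribute at most $\pi y/6\le4a_v$ to $W_v$. For $l\ne0$ we use the inequality
\[
\sum_{k\in\ZZ}\frac1{(k+x)^2+b^2}=\frac\pi b\cdot\frac{\sinh2\pi b}{\cosh2\pi b-\cos2\pi x}\le\frac\pi b\coth\pi b
\]
with $b=|l|y$, together with $|\omega|\ge|l|y$. Since $\coth\pi y<1.01$, these terms contribute at most
\[
1.01\sum_{l\ge1}\frac{e^{-2\pi l^2/N^2}}{l}
\le1.01\Bigl(1+\log N+\int_1^\infty e^{-2\pi x^2}\frac{dx}x\Bigr)\le2\log N .\qedhere
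\]
\end{proof}

\section{A measure on the character group}\label{sec:measure}

Define
\[
m=\sum_vd_vm_v,\qquad m_\infty=\sum_{v\mid\infty}d_vm_v,\qquad W=\sum_vd_vW_v,\qquad B=2d\log N .
\]

\begin{proposition}\label{uniform}
The following inequalities hold.
\begin{enumerate}
\item[(i)] $|m(\psi)-W/t|\le B/t$ for every $\psi\in T^\vee$.
\item[(ii)] $t\le8(W+B)$.
\item[(iii)] $dh\le31\,W$.
\item[(iv)] $\sum_\psi m_\infty(\psi)\le4r(W+B)/t+B$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $P=\sum_vd_vP_v$. By \eqref{eq:global}, we have $P(Q)=\sum_vd_v(P_v(Q)-\lambda_v(Q))$ for $Q\ne0$. Lemmas \ref{finiteerror} and \ref{archerror} and the product formula give
\[
\sum_{Q\in T\setminus\{0\}}|P(Q)|\le d\log N+2d\le B .
\]
Fourier inversion on $T$ gives $t\,m(\psi)=W+\sum_{Q\ne0}P(Q)\overline{\psi(Q)}$. This proves (i).

For each archimedean place $v$, part (i) gives
\[
d_va_v\le m(\psi_v)\le(W+B)/t .
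\]
So (ii) follows from Lemma \ref{archmass}(i), and (iv) follows by summing Lemma \ref{archmass}(iii) with weights $d_v$. Part (iii) follows from Lemma \ref{archmass}(ii) and \eqref{eq:mfinite}.
\end{proof}

\section{Proof of Theorem \ref{first}}\label{sec:first}

\subsection{The case $W<6B$}
Proposition \ref{uniform}(ii) gives $t^*\le t\le56B=112\,d\log N$, which implies \eqref{eq:one}. Part (iii) gives $h<372\log N$. So the last term of \eqref{eq:two} exceeds $t$, and \eqref{eq:two} holds as well.

From now on we assume that $W\ge6B$.

\subsection{Isolating the places}
Let $\Psi\subseteq T^\vee$ be the set of characters of order $N$. It has $t^*$ elements. For $k$ prime to $N$, let $\bar k$ be an inverse of $k$ modulo $N$. The map $\psi\mapsto\psi^{\bar k}$ permutes $\Psi$. For a real function $f$ on $\Psi$, put
\[
(Af)(\psi)=\sum_{\substack{k\ge1\\(k,N)=1}}\frac{f(\psi^{\bar k})}{k^2}.
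\]
By M\"obius inversion, the operator $A$ is invertible, and
\[
(A^{-1}f)(\psi)=\sum_{\substack{k\ge1\\(k,N)=1}}\frac{\mu(k)f(\psi^{\bar k})}{k^2}.
\]
On both $\ell^1(\Psi)$ and $\ell^\infty(\Psi)$, the norm of $A^{-1}$ is at most $\zeta(2)/\zeta(4)=15/\pi^2$. On constant functions, $A^{-1}$ is multiplication by
\[
\gamma=\prod_{p\nmid N}(1-p^{-2})\ge6/\pi^2 .
\]

Let $\Sigma$ be the set of $s$ finite places in Lemma \ref{split}. Define a function on $\Psi$ by
\[
\nu=\sum_{v\in\Sigma}d_va_v\bigl(\delta_{\psi_v}+\delta_{\psi_v^{-1}}\bigr),
\]
where $\delta_\psi$ is the indicator function of $\{\psi\}$. Since $T^\vee$ has exponent $N$, a power $\psi_v^k$ has order $N$ exactly when $\psi_v$ has order $N$ and $(k,N)=1$. So \eqref{eq:mfinite} shows that
\[
m=A\nu+m_\infty\qquad\text{on }\Psi .
\]
By Proposition \ref{uniform}(i), we can write $m=W/t+\varepsilon$ with $\|\varepsilon\|_\infty\le B/t$. Therefore
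\begin{equation}\label{eq:nu}
\nu=\gamma\,\frac Wt+A^{-1}\varepsilon-A^{-1}m_\infty\qquad\text{on }\Psi .
\end{equation}

\subsection{Concluding the proof}
Let $z$ be the number of $\psi\in\Psi$ with $\nu(\psi)=0$. The function $\nu$ is supported on at most $2s$ characters, so $t^*\le2s+z$.

Sum \eqref{eq:nu} over these $z$ characters. This gives
\[
\frac6{\pi^2}\cdot\frac{zW}t\le\frac{15}{\pi^2}\Bigl(\frac{zB}t+\sum_\psi m_\infty(\psi)\Bigr).
\]
With Proposition \ref{uniform}(iv), we get
\[
z\bigl(W-\tfrac52B\bigr)\le10\,r(W+B)+\tfrac52\,tB .
\]
Since $W\ge6B$, we have $W-\frac52B\ge\frac12(W+B)$. Hence
\[
z\le20\,r+\frac{5tB}{W+B}.
\]

By Proposition \ref{uniform}(ii), the last term is at most $40B=80\,d\log N$. As $r\le d$, this proves \eqref{eq:one}. By part (iii), the same term is at most $310\,t(\log N)/h$. This proves \eqref{eq:two}.\qed

\section{Proof of Theorem \ref{second}}\label{sec:second}

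Take $T=E(K)_{\rm tors}$. We have $N\le t\le N^2$, so we may assume that $N\ge10$. We will use the standard estimate
\[
t/t^*\le N/\varphi(N)\ll L(N).
\]

Suppose first that $t^*\le4s$. Then $t\ll S\,L(t)$, and so $t\ll S\,L(S)$. By Lemma \ref{split}, we also have $Nt\ll D\,L(N)$. In particular $N\ll D$, and hence $Nt\ll D\,L(D)$. Since $N^2\le Nt$ and $t^{3/2}\le Nt$, we obtain
\[
N\ll(D\,L(D))^{1/2},\qquad t\ll(D\,L(D))^{2/3}.
\]
So all the assertions hold in this case.

Now suppose that $t^*>4s$. Then \eqref{eq:one} gives $t^*\le224\,d\log N$. Hence $t\ll d(\log t)L(t)$, and so
\[
N\le t\ll d\log(2d)L(d).
\]
This proves the two bounds of the theorem. It also shows that $t/t^*\ll L(d)$ and $\log N\ll\log(2d)$.

Consequently, if $C$ is large enough and $h\ge C\log(2d)L(d)$, then the last term of \eqref{eq:two} is at most $t^*/4$. In that case \eqref{eq:two} gives
\[
t^*\le t^*/2+20d+t^*/4 .
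\]
So $t^*\le80d$, and $N\le t\ll d\,L(d)$.\qed

\section{Consequences for general Galois images}\label{sec:curves}

Theorem \ref{first} applies to every subgroup of $\GL_2(\Zhat)$ that has a small orbit on torsion vectors.

\begin{corollary}\label{cor}
Let $G$ be an open subgroup of $\GL_2(\Zhat)$ and let $N\ge10$. Suppose that some vector of order $N$ in $(\ZZ/N\ZZ)^2$ has a $G$-orbit of size $n$. Let $E/K$ be an elliptic curve such that the image of $\rho_E$ lies in a conjugate of $G$. Let $S'$ be the number of finite places of $K$ at which $j$ is not integral. Then
\[
\frac{\varphi(N)}n\le112\,d\log N+\min\Bigl\{2S',\ \frac{3D}N\Bigr\}.
\]
\end{corollary}

\begin{proof}
The curve $E$ has a point $Q$ of order $N$ over an extension $K'/K$ of degree at most $n$. Over $K'$, the $j$-invariant has at most $nS'$ poles, and the logarithm of the norm of its denominator is at most $nD$. Apply \eqref{eq:one} and Lemma \ref{split} to $T=\langle Q\rangle$ over $K'$, and divide by $n$. Since $2/\log2<3$, the result follows.
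\end{proof}

\begin{remark}
Runge's method \cite{BPa} bounds the height of a point of $X_G$ when the number of infinite places plus the number of poles of $j$ is less than the number of Galois orbits of cusps. The curve $X_1(N)$ has $\varphi(N)/2$ rational cusps that correspond to N\'eron $N$-gons. The case $n=1$ of Corollary \ref{cor} shows that no non-cuspidal point of degree $d$ exists at all whose number of poles falls short of $\varphi(N)/2$ by more than $56\,d\log N$.
\end{remark}

\end{document}
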